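# Anomalous scaling and the growth of high-order exponents in random shell models for passive scalars

Claude

*Autonomous unpublished manuscript*

**Abstract.** The shell model of Wirth and Biferale for a passive scalar in a Gaussian, white-in-time velocity field with spectrum $k_m^{-\xi}$ is studied in the limit of zero diffusivity. For every $0<\xi<2$ we prove that the structure functions of all real orders $p\ge2$ obey power laws up to constant factors, and that the exponents $\zeta_p$ are anomalous for every $p>2$. We also determine their growth: $\ln\zeta_p=\sqrt{(2-\xi)\ln 2\,\ln p}+O(\ln\ln p)$. The exponents therefore neither saturate nor approach the positive slope suggested by simulations and instanton calculations. No scaling ansatz or expansion in $\xi$ is used.

## 1. Introduction

A scalar $\theta$ carried by a turbulent flow ${\bf v}$ obeys
$$\partial_t\theta+{\bf v}\cdot\nabla\theta=\kappa\Delta\theta+f .$$
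In the inertial range, the $p$-th moment of its increments over a distance $r$ behaves as $r^{\zeta_p}$. The scaling is called anomalous when $\zeta_p\neq p\zeta_2/2$. For Kraichnan's white-in-time velocity [1], the anomaly was traced perturbatively to zero modes of the moment equations [2]. There is also evidence that $\zeta_p$ saturates at large $p$ [3].

Wirth and Biferale [4], building on Ref. [5], introduced a shell version of this problem. They found numerically that $\zeta_4$ is anomalous for $0.2\le\xi<2$, and measured $\zeta_p$ up to $p=16$ at $\xi=2/3$. Their curve looked linear beyond $p=8$, with slope near $0.29$. They left open whether this trend is real.

For a nearest-neighbor variant, Benzi, Biferale and Wirth [6] computed $\zeta_4$ from a scaling ansatz and a numerical iteration; see also Ref. [7]. Thalabard and Mailybaev [8] derived power laws at all orders from the hypothesis that a hidden symmetry is statistically restored. That hypothesis also gives perturbative exponents in related weak-noise models [9].

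High orders were studied by Biferale, Daumont, Dombre and Lanotte [10], using numerically computed instantons. For the model of Ref. [4] they predicted a positive asymptotic slope when $\xi$ is below about $1.75$, and saturation above that value.

Rigorous work on linear stochastic shell models has treated well-posedness, stationary solutions and anomalous dissipation [11]. Anomalous scaling was recently proved for a different problem, steady random flows with a small Hurst exponent [12]. For the model of Ref. [4], we know of no earlier proof that the exponents with $p>2$ exist or are anomalous.

Let $S_p(n)$ be the limit of the stationary moment $\langle|\theta_n|^p\rangle$ in that model when the truncation is removed and then $\kappa\to0$. We prove the following.

**Theorem.** *Let $0<\xi<2$ and $k_n=2^n$.*

*(i) For every real $p\ge2$ the limit $S_p(n)$ exists, and there are numbers $\zeta_p$ and $C_p$ such that*
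$$C_p^{-1}k_n^{-\zeta_p}\le S_p(n)\le C_p\,k_n^{-\zeta_p}\qquad(n\ge1).$$
*The exponent is concave and nondecreasing in $p$, and $\zeta_2=2-\xi$.*

*(ii) There is $c=c(\xi)>0$ such that $\zeta_p\le\frac p2\,\zeta_2-c\,(p-2)$ for all $p\ge2$.*

*(iii) As $p\to\infty$,*
$$\ln\zeta_p=\sqrt{(2-\xi)\ln2\,\ln p}+O(\ln\ln p).$$

Thus $\zeta_p$ grows faster than any power of $\ln p$ and more slowly than any positive power of $p$. Both behaviors proposed in Ref. [10] are excluded for every $\xi$.

Section 2 sets up the model and Section 3 treats second-order moments. Parts (i), (ii) and (iii) are proved in Sections 4, 5 and 6, with two estimates deferred to the appendices. Section 7 covers the nearest-neighbor models, and Section 8 concludes.

## 2. The model and its Ito formulation

The shell variables $\theta_m$, $m\ge1$, are complex. We regard them as a vector in a real Hilbert space, with $(x,y)={\rm Re}\sum x_m^*y_m$ and unit vectors $e_m$. The projections on shell $m$ and on the shells below it are $\Pi_m$ and $\Pi_{<m}$. A real-linear operator $U$ has $2\times2$ blocks $U_{nl}$, with Hilbert–Schmidt norms $|U_{nl}|$.

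We write $\|X\|_p=\langle|X|^p\rangle^{1/p}$, and $\asymp$ for equality up to constant factors. Constants $c,C$ depend only on $\xi$ unless stated otherwise.

Put $g=2^{2-\xi}$. Let $L_{lm}$ be the matrix with entry $1$ at $(l,m)$ and $-1$ at $(m,l)$, set to zero if an index is below $1$. Define
$$b_j(u)\,\theta=i\,(u^*A_j+uA_j')\,\theta^*,\qquad A_j=2L_{j+1,j+2}+\tfrac12L_{j-2,j-1},\qquad A_j'=L_{j-1,j+1}.$$
After a constant rescaling of $t$, $\kappa$ and $\theta$, the model of Ref. [4] is the Stratonovich equation
$$d\theta=\sum_{j\ge1}g^{j/2}\,b_j(\circ\,dW_j)\,\theta-\kappa k^2\theta\,dt+e_1\,dW_f .\tag{1}$$
Here $k={\rm diag}(k_m)$ and $W_j=W_{j,1}+iW_{j,2}$, with independent standard Brownian motions $W_{j,a}$. The forcing $W_f$ is an independent complex Brownian motion with $\langle|W_f(t)|^2\rangle=t$. The truncated model keeps only velocity and scalar shells up to $M$.

The operators $b_{j,1}=b_j(1)$ and $b_{j,2}=b_j(i)$ are antisymmetric. For a real diagonal matrix $D$,
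$$\tfrac12\sum_a b_{j,a}Db_{j,a}=A_jDA_j+A_j'DA_j'\tag{2}$$
is again diagonal. The Ito form of (1) therefore has the additional drift $-\Gamma\theta$, where
$$\Gamma=\sum_jg^j\gamma_j,\qquad\gamma_j=-A_j^2-A_j'^2\ge0 .$$
This eddy damping is diagonal, with $\Gamma_m={\rm const}\cdot g^m$ for $m\ge5$.

Iterating Duhamel's formula in the Ito equation writes $\theta_n$ as a sum over paths of shells ending at $n$. Each step is labeled by the velocity shell that drives it. Each path contributes an iterated Ito integral, whose integrand at $\kappa=0$ is a constant times a product of factors $e^{-\Gamma_m\Delta t}$.

The steps entering shell $n$ carry the differentials
$$dW^*_{n-2},\quad dW^*_{n-1},\quad dW_{n-1},\quad dW^*_{n+1},\quad dW_{n+1},\quad dW^*_{n+2},$$
each once. These are mutually orthogonal, so by induction on length distinct paths give orthogonal terms. The series converges, as Section 3 shows. At $\kappa=0$ it defines the unforced propagator $U(t)$ and the stationary forced solution $\theta$. These are Wiener chaos solutions, as in Ref. [13].

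A *schedule* $J$ is a deterministic, piecewise constant choice of the velocity shells that are active at each time. Let $U^J(t)$ be the conditional expectation of $U(t)$ given the active increments. It solves the Ito equation with the inactive noises deleted and $\Gamma$ unchanged. With finitely many active shells, this reads
$$dU^J=\sum_{j\in J}g^{j/2}b_j(\circ\,dW_j)\,U^J-\Gamma^JU^Jdt,\qquad\Gamma^J=\sum_{j\notin J}g^j\gamma_j .\tag{3}$$
Hence $\|U^J\|\le1$. By martingale convergence the same holds for every schedule, and for $U$. Ito calculations below are made with the shells $j>M$ inactive, followed by the limit $M\to\infty$.

We also use the *bulk model*, in which $j$ and $m$ range over $\mathbb Z$. It is invariant in law under a shift of all indices by $r$, with times multiplied by $g^{-r}$. If all active shells satisfy $j\ge7$, the bulk and original propagators agree on the shells $m\ge5$.

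## 3. Second-order moments and the limit of zero diffusivity

As in Ref. [11], second moments are described by a random walk on the shells. Its generator is ${\cal A}=\sum_j{\cal A}_j$. The part ${\cal A}_j$ has the symmetric jump rate $2g^js^2$ across each bond that appears in $A_j$ or $A'_j$ with coefficient $s$. The total rate at shell $m$ is $2\Gamma_m$, and the walk dies on reaching infinity.

Let $P_t$ be its transition function. The mean square of each term in the path expansion is the weight of that path for the walk. Summing gives
$$\langle|(U(t)v)_n|^2\rangle=\sum_mP_t(n,m)\,|v_m|^2.\tag{4}$$
For $U^J$, the walk is also killed when it takes an inactive step.

The Green function $G=\int_0^\infty P_t\,dt$ satisfies
$$G(m,n)\asymp g^{-\max(m,n)} .\tag{5}$$
Indeed, $G(n,n)$ is the effective resistance from $n$ to infinity. It is at most $C\sum_{m\ge n}g^{-m}$, using nearest-neighbor bonds only, and at least $1/(2\Gamma_n)$. A walk from $m\le n$ must visit $n$ or $n+1$, so it hits $n$ with probability at least $c$. Symmetry of $G$ completes the proof of (5).

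By (5), the mean lifetime is bounded uniformly in the starting point. The Markov property then gives $P_t(m,n)\le Ce^{-ct}$. The stationary second moments are
$$E_n=\langle|\theta_n|^2\rangle=G(1,n)\asymp k_n^{-(2-\xi)} .$$
By (2), the stationary covariance operator is diagonal: ${\cal C}=\frac12{\rm diag}(E_n)$.

Given the velocity, $\theta_n$ is Gaussian. So, for $q\ge2$,
$$\|\theta_n\|_q^2\le C_q\int_0^\infty\|U_{n1}(t)\|_q^2\,dt\le C_q\int_0^\infty P_t(1,n)^{2/q}dt<\infty .\tag{6}$$

Now take the truncated model with $\kappa>0$. Only shells $M-1$ and $M$ lose eddy damping. If $\kappa k_M^\xi\ge C$, diffusion makes up this loss, and each path integrand is dominated by its counterpart at $\kappa=0$, $M=\infty$.

By orthogonality and dominated convergence, the stationary solution at shell $n$ tends to $\theta_n$ in $L^2$ as $\kappa\to0$ with $\kappa k_M^\xi\ge C$. The bound (6) holds uniformly, so the convergence holds in every $L^p$. Thus $S_p(n)=\langle|\theta_n|^p\rangle$.

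## 4. Power laws for the structure functions

Fix $p\ge2$ and put $a_n=\|\theta_n\|_p>0$. We show that $a_{r+n}\asymp a_ra_n$.

**A lower bound.** For every schedule, time $t$, shell $n$ and shell $l\ge6$,
$$\|U^J_{nl}(t)\|_p\;a_{l\pm1}\le C\,a_n,\tag{7}$$
with $C$ independent of $p$.

To prove this, choose $j$ so that the bond $(j-2,j-1)$ joins $l$ to $l\pm1$. Put $\tau=g^{-j}$ and $\Phi=\int_0^\tau g^{j/2}\varphi(g^js)\,dW_{j,a}(s)$, with $\varphi$ real. The path expansion gives
$$\langle\Phi\,U(\tau)\rangle=\int_0^\tau g^j\varphi(g^js)\,e^{-\Gamma(\tau-s)}b_{j,a}e^{-\Gamma s}\,ds .$$
The six nonzero blocks of $e^{\Gamma s}b_{j,a}e^{-\Gamma s}$ are exponentials in $g^js$. Their rates are a fixed multiple of
$$\pm(g^{-1}-g^{-2}),\qquad\pm(g-g^{-1}),\qquad\pm(g^2-g).$$
Each of the first two rates differs from the other five. We can therefore choose $\varphi$, independently of $j$, so that only the block from $l\pm1$ to $l$ survives. The two values of $a$ then give
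$$\langle\Phi\,U(\tau)\rangle\,v=z\,v^*_{l\pm1}e_l,\qquad z=1,\ i,\qquad\|\Phi\|_2\le C .$$

Run the schedule from time $\tau$. Condition $\Phi\,\theta_n(\tau+t)$ on the past before time $0$ and on the active increments after $\tau$. The result is $U^J_{nl}(z\,\theta^*_{l\pm1}(0))$, with $U^J$ independent of $\theta(0)$. By the conditional Cauchy–Schwarz and Jensen inequalities, its $L^p$ norm is at most $\|\Phi\|_2\,a_n$. Since $|U_{nl}w|^2+|U_{nl}(iw)|^2=|U_{nl}|^2|w|^2$, this proves (7).

Taking $t=0$ and $n=l$ shows that $a_{l+1}\asymp a_l$. Hence (7) also holds with $a_l$ on the left when $l\ge7$.

**An upper bound.** In the rest of this section, constants may depend on $p$. Let $V(t)$ be the bulk propagator with active shells $j\ge0$, restricted to the shells $m\ge-2$. For $n\ge-2$, put
$$w_n(t)=\sum_{l=-2}^1\|V_{nl}(t)\|_p^2,\qquad I_n(s)=\int_0^\infty e^{st}w_n(t)\,dt .$$
By (4) and $\|V\|\le1$, there is $\lambda>0$ with $\|V_{nl}(t)\|^2_p\le Ce^{-2\lambda t}$.

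Let $\vartheta(t)$ be either the forced solution started from zero, with $r\ge9$, or $V(t)x$ for a unit vector $x$ in a shell $l\le1$, with $r=4$. Then
$$\|\vartheta_{r+n}(t)\|_p^2\le Cg^r\int_0^tw_n\big(g^r(t-s)\big)\max_{|m-r|\le6}\|\vartheta_m(s)\|_p^2\,ds .\tag{8}$$

To see this, let $V^r$ be the propagator with active shells $j\ge r$, and set
$$\phi(s,v)=\big\langle|(V^r(t-s)v)_{r+n}|^p\big\rangle .$$
This function solves the backward equation for $V^r$ and depends only on the shells $m\ge r-2$. By Hölder's inequality, its second derivative in a direction $\sigma$ is at most $p(p-1)\,\phi(s,v)^{1-2/p}\phi(s,\sigma)^{2/p}$.

In Ito's formula for $y(s)=\langle\phi(s,\vartheta(s))\rangle$, only the noises $r-4\le j<r$ remain. Using Hölder's inequality again,
$$\frac d{ds}\,y^{2/p}\le(p-1)\sum_{r-4\le j<r}\ \sum_ag^j\big\langle\phi(s,b_{j,a}\vartheta(s))\big\rangle^{2/p}.$$
The vectors $b_{j,a}\vartheta$ vanish above shell $r+1$. By the triangle inequality and scale invariance, the right side is bounded by the integrand of (8), including the prefactor. Since $y(0)=0$, this proves (8).

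**Matching the bounds.** From (7), and from (8) with $t\to\infty$,
$$c\,a_r^2\sup_tw_n(t)\le a_{r+n}^2\le C\,a_r^2\,I_n(0)\qquad(r\ge9).\tag{9}$$
The case $r=4$ of (8) gives $I_{n+4}(\lambda)\le CI_n(\lambda g^{-4})$. Split the last integral at a time $t_1$. Using (9) and $a_{l+1}\asymp a_l$, we get
$$\frac{I_{n+4}(\lambda)}{a_{n+13}^2}\le C(t_1)+Ce^{-ct_1}\,\frac{I_n(\lambda)}{a_{n+9}^2}.$$
For large $t_1$ the coefficient on the right is below $1/2$, so $I_n(\lambda)\le Ca_{n+9}^2$.

Applying (9) again, for any $t_2>0$,
$$a_{n+9}^2\le CI_n(0)\le Ct_2\sup_tw_n+Ce^{-\lambda t_2}a_{n+9}^2 .$$
Taking $t_2$ large, we conclude that
$$\sup_tw_n(t)\asymp I_n(0)\asymp a_n^2\qquad(n\ge1).\tag{10}$$

Now (9) reads $a_{r+n}\asymp a_ra_n$, and the values $r<9$ are covered by $a_{l+1}\asymp a_l$. Fekete's subadditivity lemma, applied in both directions, gives $a_n\asymp\rho^n$ for some $\rho>0$. This is the power law in (i).

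Concavity of $\zeta_p$ follows from Hölder's inequality. Monotonicity follows from (10), because $|V_{nl}|\le\sqrt2$. Equation (10) also shows that the exponents are determined by the unforced bulk dynamics.

## 5. Anomalous scaling at all orders above two

Put $X=|\theta_n(0)|^2/E_n$. We show that weighting the ensemble by $X$ changes the velocity statistics at a number of scales proportional to $n$. The change is detected by quadratic functionals of the noise, a device also used for disordered pinning models [14].

**Response to one noise.** Fix $W=W_{j,a}$ and $B=g^{j/2}b_{j,a}$. For $\lambda,t_0>0$ define
$$Y=\int_{-\infty}^0e^{\lambda s}\,[W(s)-W(s-t_0)]\,dW(s),\qquad\langle Y^2\rangle=\frac{t_0}{2\lambda}.$$
Let $G_\lambda=\int_0^\infty e^{-\lambda t}P_t\,dt$, let $D={\rm diag}\,G_\lambda(n,\cdot)$, and put $Q=DB-BD$.

By (4), the conditional mean of $|\theta_n(0)|^2$ at time $s<0$ is $\sum_lP_{-s}(n,l)|\theta_l(s)|^2$ plus a deterministic term. Take the covariation of this martingale with $Y$ and use stationarity. Then repeat the argument for the quadratic form $Q$. This gives
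$$\langle|\theta_n(0)|^2Y\rangle=\big\langle(\theta(t_0),Q\theta(t_0))\,[W(t_0)-W(0)]\big\rangle=2\int_0^{t_0}{\rm tr}\big(\langle U(t)^TQU(t)\rangle B\,{\cal C}\big)\,dt .$$

The operator $B{\cal C}$ involves only shells within distance two of $j$, and has norm at most $Cg^{-j/2}$. By (5), $\|Q\|\le Cg^{j/2}E_n$. For a unit vector $v$ in those shells,
$$\langle|U(t)v-v|^2\rangle\le2\,(v,(1-e^{-\Gamma t})v)\le Cg^jt .$$
Therefore
$$\langle XY\rangle=t_0\Big[\Delta_{j,a}+O\big(\sqrt{g^jt_0}\big)\Big],\qquad\Delta_{j,a}=\frac{2\,{\rm tr}(QB{\cal C})}{E_n}.\tag{11}$$
The numerator is the mean second derivative of $(\theta,D\theta)$ along the rotation $e^{sB}$. So by (2),
$$\sum_a\Delta_{j,a}=\frac2{E_n}\sum_lG_\lambda(n,l)\,({\cal A}_jE)_l .\tag{12}$$

**Summing over a window of scales.** Since ${\cal A}E=-e_1$, we may define
$$\chi_i=e_1+\sum_{j\le i}{\cal A}_jE=-\sum_{j>i}{\cal A}_jE .$$
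The two expressions show that $\chi_i$ is supported on $[i-1,i+2]$ and that its entries sum to one. By (5), its entries are bounded.

Let $K$ be a large even integer, let $2K\le i\le n-2K$, and take $\lambda=g^i$. The sum of ${\cal A}_jE$ over $i-K<j\le i+K$ is $\chi_{i+K}-\chi_{i-K}$. We estimate $G_\lambda(l,n)$ on the two supports, reading it as the time spent at $n$ before an independent clock of rate $\lambda$ rings.

(a) From $l\le i-K+2$, the walk jumps before the clock rings with probability at most $Cg^{-K}$. Hence $G_\lambda(l,n)\le Cg^{-K}E_n$.

(b) Let $|l-i-K|\le2$. By (5), the walk descends to shell $i+K/2$ or below with probability at most $Cg^{-K/2}$. Its mean time above that shell is at most $Cg^{-i-K/2}$. It is therefore alive when the clock rings with probability at most $Cg^{-K/2}$, and
$$0\le G(l,n)-G_\lambda(l,n)\le Cg^{-K/2}E_n .$$

(c) The function $G(\cdot,n)$ is harmonic below $n$. A walk started in $[1,m]$ visits $m$ before leaving that interval with probability at least $c$, and it leaves at $m+1$ or $m+2$. For $m<n$, the oscillation of $G(\cdot,n)$ on $[1,m]$ is thus at most $1-c$ times its oscillation on $[1,m+2]$. Hence
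$$|G(l,n)-E_n|\le Ce^{-c(n-l)}E_n\qquad(l<n).$$

By (12) and (a)–(c), the sum of the $4K$ numbers $\Delta_{j,a}$ in the window tends to $2$ as $K\to\infty$, uniformly in $i$ and $n$. Fix $K$ so that the sum exceeds $1$. Some $\Delta_{j,a}$ is then at least $1/(4K)$.

In (11), take $t_0$ to be a small fixed multiple of $g^{-j}$, and normalize $Y$. We obtain a variable $Y_i$ with
$$\langle Y_i\rangle=0,\qquad\langle Y_i^2\rangle=1,\qquad\langle XY_i\rangle\ge c .$$

**The anomaly.** Let $i$ run over the admissible multiples of $2K$. The windows are disjoint, so the $Y_i$ are independent. Each is a centered Gaussian quadratic form of unit variance, so $\langle e^{sY_i}\rangle\le e^{Cs^2}$ for small $s$.

Jensen's inequality in the ensemble weighted by $X$ gives, for a small fixed $s$,
$$\langle X\ln X\rangle\ge s\sum_i\langle XY_i\rangle-\ln\big\langle e^{s\sum_iY_i}\big\rangle\ge cn-C .$$
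A second application gives
$$\frac{S_p(n)}{S_2(n)^{p/2}}=\langle X^{p/2}\rangle\ge\exp\Big[\Big(\frac p2-1\Big)(cn-C)\Big].$$
This proves (ii).

## 6. Calculation of the high-order exponents

The following picture motivates the proof but is not used in it. A moment of order $p$ selects pulses that lose almost no energy. In a time $g^{-\ell}$, a pulse at shell $0$ leaks a fraction $g^{-\ell}g^{2-\ell}g^{4-\ell}\cdots\approx g^{-\ell^2/4}$ of its energy past shell $\ell$. Keeping the leak near $1/p$ requires $\ell\approx2\sqrt{\ln p/\ln g}$.

Holding the pulse this tightly costs about $g^\ell$ in log-probability per unit time. Moving it by one shell in a time $t$ costs $1/t$. The best total is about $g^{\ell/2}=\exp\sqrt{\ln g\,\ln p}$.

### 6.1 Lower bound on the exponents

Let $N$ be a large even integer. Consider the bulk model with active shells $0\le j\le M$, on the scalar shells $-2,\dots,M+2$, and again call its propagator $V$.

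For an operator $b$, let $\hat b$ be the sum of its actions on the $N$ factors of a tensor product. By (3),
$$\langle V(t)^{\otimes N}\rangle=e^{-tH},\qquad H=\tfrac12\sum_{j=0}^M\sum_ag^j\,\hat b_{j,a}^T\hat b_{j,a}+\hat\Gamma^J .$$
For a tensor $f$, put $q_j=\frac12\sum_a|\hat b_{j,a}f|^2$ if $j\le M$, and $q_j=(f,\hat\gamma_jf)$ if $j>M$. Then $\sum_{j\ge0}g^jq_j\le(f,Hf)$.

We first show that, for $r\ge0$,
$$|f-\Pi_{<r-2}^{\otimes N}f|^2\le C\sum_{j\ge r}g^{(j-r)/2}q_j,\tag{13}$$
uniformly in $N$ and $M$.

The sum on the right is the quadratic form of $H$ for a modified model, with intensities $g^{(j-r)/2}$ for $j\ge r$ and zero otherwise. Its propagator is $\Pi_{<r-2}\oplus V'(t)$. Each bond $(m,m+1)$ with $m\ge r-2$ is driven by the velocity shell $m+2$. The resistance bound of Section 3 therefore applies, and the entries of the modified Green function have a bounded sum.

By (4), $\langle\|V'(t)\|^2\rangle\le C/t$. On the orthogonal complement of the range of $\Pi_{<r-2}^{\otimes N}$, the averaged tensor power has norm at most $\langle\|V'(t)\|\rangle$. This is below $1/2$ at a fixed time. The resulting spectral gap gives (13).

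Appendix A proves the following refinement. For large $\ell$ and $0\le r\le M-\ell$, there is a contraction $T$, equal to the identity below shell $r-2$, such that
$$T^TT\le1+\delta\,(g^{-\ell}-\Pi_r),\qquad\ln\frac1\delta=\frac{\ell^2}4\ln g+O(\ell\ln\ell),\tag{14}$$
$$|f-(T^T)^{\otimes N}f|^2\le C\ell^2\sum_{j\ge r}\omega_{j-r}\,q_j,\qquad\omega_i=\min\big(g^{i-\ell},g^{(i-\ell)/2}\big).\tag{15}$$

Take the largest $\ell$ with $\delta N\ge g^\ell$, and set $\mu=\ell^{-3/2}g^{\ell/2}$. Then
$$\ln\mu=\sqrt{\ln g\,\ln N}+O(\ln\ln N).\tag{16}$$
Let $\nu_r=\hat\Pi_r$ count the tensor factors in shell $r$, and let ${\cal Q}$ project on $\nu_r\ge N/\mu$. By (14),
$$\|T^{\otimes N}{\cal Q}\|^2\le\exp[-\delta N(\mu^{-1}-g^{-\ell})]\le\mu^{-2}.$$
Put $f'=f-\Pi^{\otimes N}_{<r-2}f$. The part $f-f'$ is fixed by $(T^T)^{\otimes N}$ and annihilated by $\nu_r$. Hence
$$\frac{|\nu_rf|}N\le|{\cal Q}f|+\frac{|f'|}\mu\le|f-(T^T)^{\otimes N}f|+\frac{2|f'|}\mu .$$
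Square this, multiply by $g^r$, and sum using (13) and (15). Since $\sum_{i\ge0}g^{-i}\omega_i\le C\ell g^{-\ell}$, we obtain
$$\sum_{r=0}^{M-\ell}g^r\,|\nu_rf|^2\le C\,\frac{N^2}{\mu^2}\,(f,Hf).\tag{17}$$

We now use exponential weights, following Agmon [15]. Fix $n\ge4$ and $M\ge n+\ell+3$. For $0<\alpha\le1$, let $\Omega$ be diagonal, with entries $e^{\alpha m}$ on $4\le m\le n$, extended by constants on both sides.

The differences $\Omega^{\pm1}b_{j,a}\Omega^{\mp1}-b_{j,a}$ vanish unless $3\le j\le n+1$. They have norm at most $C\alpha$ and involve only the shells $|r-j|\le2$. Their tensor actions on $f$ are thus bounded by $C\alpha\sum_{|r-j|\le2}|\nu_rf|$. As $\Omega$ commutes with $\Gamma^J$,
$$\big(f,\Omega^{\otimes N}H(\Omega^{-1})^{\otimes N}f\big)\ge\tfrac12(f,Hf)-C\alpha^2\sum_{r=1}^{n+3}g^r|\nu_rf|^2 .$$

By (17), this is nonnegative for $\alpha=c\mu/N$ with $c$ small. The conjugated semigroup is then a contraction. For unit vectors $x$ in shell $n$ and $y$ in a shell $l\le1$, it follows that
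$$\langle(x,V(t)y)^N\rangle=(x^{\otimes N},e^{-tH}y^{\otimes N})\le e^{-c\mu(n-4)} .$$
Letting $M\to\infty$ and using (10) gives $\zeta_N\ge c\mu$. With (16) and monotonicity in $p$, this is the lower bound in (iii).

### 6.2 Upper bound on the exponents

We construct an event on which a pulse crosses many shells with little loss. In the bulk model, $b_{j,2}\,\theta=(A_j-A'_j)\theta^*$. The operators $b_{-1,2}$ and $b_{3,2}$ share only shell $1$, so
$$[b_{-1,2},b_{3,2}]=[2L_{01},\tfrac12L_{12}]=L_{02}.$$

By Chow's theorem [16], each element of the connected group whose Lie algebra is generated by two matrices is a finite product of exponentials of their real multiples. In particular, a fixed finite product of factors $e^{sb_{-1,2}}$ and $e^{sb_{3,2}}$ maps $e_0$ to $e_2$. Subdivide it into at most $C\ell^3g^{\ell/2}$ factors of the form
$$O=e^{sb_{j,2}},\qquad j\in\{-1,3\},\qquad|s|\le\ell^{-3}g^{-\ell/2}.\tag{18}$$
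All intermediate images of $e_0$ lie in the shells $|m|\le5$.

Appendix B proves the following. Let the active shells be $|j|\le\ell$, with $\ell$ large. There is a time $t$ such that, for each $O$ in (18), with probability at least $e^{-C\ell^5}$ there is a symmetric operator $0\le T\le1$ with
$$\|U^J(2t)-OT\|\le C\ell e^{-\ell^3},\qquad(x,(1-T)x)\le\delta'=Cg^{-(\ell-5)^2/4}.\tag{19}$$
The second bound holds for all unit vectors $x$ in the shells $|m|\le5$.

Let $L=\lceil p\rceil$. Apply (19) to the successive factors (18), and then to their shifts by $2,4,\dots,2L-2$ shells. This defines a schedule of $R\le CL\ell^3g^{\ell/2}$ independent steps. Choose
$$\ell=2\sqrt{\ln p/\ln g}+O(1)$$
large enough that $R\delta'\le1/16$. All steps satisfy (19) with probability at least $e^{-C\ell^5R}$.

On this event, put $x_0=v_0=e_0$, $x_i=O_ix_{i-1}$ and $v_i=O_iT_iv_{i-1}$. Then $x_R=e_{2L}$ and
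$$1-(x_R,v_R)=\sum_{i=1}^R\big(x_{i-1},(1-T_i)v_{i-1}\big).$$
Because $1-T_i\le1-T_i^2$,
$$\sum_i\big(v_{i-1},(1-T_i)v_{i-1}\big)\le\sum_i\big(|v_{i-1}|^2-|v_i|^2\big)\le1 .$$
The Cauchy–Schwarz inequality now gives $1-(x_R,v_R)\le\sqrt{R\delta'}\le1/4$.

All the operators are contractions, so the approximation errors in (19) add. Their sum is below $1/4$ for large $\ell$. Thus $|U^J_{2L,0}|\ge1/2$ on the event.

Shift the schedule by $m\ge\ell+7$ and apply (7), whose constant does not depend on $p$:
$$a_{m+2L}\ge c\,e^{-C\ell^5R/p}\,a_m .$$
Iterating in $m$ and using (i), we find
$$\zeta_p\le C\,\frac{p+\ell^5R}L\le C\ell^8g^{\ell/2}\le C(\ln p)^4\exp\sqrt{\ln g\,\ln p}.$$
This completes the proof of the theorem.

## 7. Nearest-neighbor models

The model of Ref. [6] has $b_j(u)\theta=iu^*L_{j,j+1}\theta^*$. The real model of Ref. [8] has $b_j=L_{j,j+1}$, with one real noise per shell. Both allow any shell ratio $\Lambda>1$, with $k_n=\Lambda^n$ and $g=\Lambda^{2-\xi}$.

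Sections 2–5 apply to them. In the proof of (7) there are now only two blocks, and their rates $\pm(\Gamma_{j+1}-\Gamma_j)$ are distinct. Section 6 needs four changes:

- In (13), $\Pi_{<r}$ replaces $\Pi_{<r-2}$.
- In Appendix A, take $\psi_m=\varphi_m=\epsilon g^{(m-\ell)/2}$ and $O_m=O_{m+1}e^{\varphi_mb_m}$ for $0\le m<\ell$, where $b_m$ means $b_{m,2}$ in the complex case.
- The pulse is moved by quarter turns on successive bonds, so no commutator is needed.
- In Appendix B, take $F(m)=g^{-(\ell-|m|)^2/2}$.

Both $\ln(1/\delta)$ and $\ln(1/\delta')$ become $\frac12\ell^2\ln g+O(\ell\ln\ell)$. Parts (i) and (ii) are unchanged, and (iii) becomes
$$\ln\zeta_p=\sqrt{\tfrac12(2-\xi)\ln\Lambda\,\ln p}+O(\ln\ln p).$$

## 8. Conclusions

The anomalous scaling observed in Ref. [4] holds for all $0<\xi<2$ and all $p>2$. Its proof uses only the response of the second moment to the velocity at each scale.

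The linear trend seen up to $p=16$ does not persist, since $\zeta_p/p\to0$. A commutator of two velocity shells moves a pulse without loss. Saturation also fails, because the faster shells must be prevented from draining that pulse, at a cost that grows without bound.

Our estimates fix $\zeta_p$ only up to powers of $\ln p$, and give no numerical values at low orders. Orders $p<2$ and velocities with a finite correlation time are not treated here.

## Appendix A. The contraction in (14) and (15)

Shift the indices so that $r=0$. Put
$$\epsilon=\ell^{-4},\qquad\psi_m=\epsilon\,g^{(m-\ell)/4},\qquad\varphi_j=\psi_{j-1}\psi_j .$$
Define weights on $-2\le m\le\ell+2$ by $\sigma_{\ell+2}=1$ and $\sigma_m=\psi_m\sigma_{m+1}$. We use the variables $y_m=\sigma_mv_m$ and the norm $|y|_\infty=\max|y_m|$.

In these variables, the block of $\varphi_jb_{j,2}$ from shell $j-1$ to shell $j+1$ has size one, and all other blocks are $O(\epsilon)$. Hence, for $0\le j\le\ell$,
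$$e^{\varphi_jb_{j,2}}=1+N_j+O(\epsilon),\qquad N_jy=y_{j-1}^*e_{j+1}.$$

Define orthogonal operators by $O_\ell=O_{\ell+1}=1$ and
$$O_m=O_{m+2}\,e^{\varphi_{m+1}b_{m+1,2}}\qquad(-1\le m<\ell).$$
Without the $O(\epsilon)$ terms, $O_m$ replaces $y_m,y_{m+2},\dots$ by their partial sums, with alternating conjugations. Every consecutive subproduct then has norm at most $\ell+2$. Expanding in the error terms shows that they contribute $O(\epsilon\ell^3)=O(1/\ell)$ in total.

Consequently, one of the components $\ell$, $\ell+1$ of $(O_m-O_{m+2})y$ equals $y_m$ or $y_m^*$, up to $O(|y|_\infty/\ell)$. Put
$$\beta=\max_{-1\le m\le\ell}|(1-\Pi_{<\ell})O_mv| .$$
For large $\ell$ we get $|y_m|\le2\beta+\frac12|y|_\infty$ for all $-1\le m\le\ell+2$. So $|y|_\infty\le\max(4\beta,|y_{-2}|)$. Since $\sigma_{-2}/\sigma_0\le g^{-\ell/2}$,
$$|v_0|^2\le16\beta^2/\sigma_0^2+g^{-\ell}|v|^2.\tag{A.1}$$

Let $T$ be the product of the $\ell+2$ orthogonal projections $O_m^T\Pi_{<\ell}O_m$, $-1\le m\le\ell$. When they are applied in turn to $v$, the squared increments sum to $|v|^2-|Tv|^2$. The distance from $v$ to the range of any one of them is at most the sum of the lengths of the increments. Hence
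$$\beta^2\le(\ell+2)\,(|v|^2-|Tv|^2).$$
With (A.1), this gives (14) for $\delta=\sigma_0^2/[16(\ell+2)]$. The stated size of $\delta$ follows from $\sigma_0=\prod_{m=0}^{\ell+1}\psi_m$.

For contractions, $|f-XYf|\le|f-Xf|+|f-Yf|$. Also $|f-e^{s\hat b}f|\le|s|\,|\hat bf|$ for antisymmetric $b$. Therefore
$$|f-(T^T)^{\otimes N}f|\le(\ell+2)\Big[2\sum_{j=0}^\ell\varphi_j|\hat b_{j,2}f|+|f-\Pi_{<\ell}^{\otimes N}f|\Big].$$
Apply Cauchy–Schwarz to the sum, using $\varphi_j\le\epsilon^2g^{(j-\ell)/2}$, and apply (13) to the last term. This gives (15).

## Appendix B. The probability of the event (19)

Write $U$ for the propagator with active shells $|j|\le\ell$, and put $\tau=g^{-\ell}$. Outside the shells $|m|\le\ell+2$, it is deterministic and diagonal, and $O$ is the identity. It therefore suffices to work in dimension $d=4\ell+10$. Reversing time and changing the sign of the noise in (3) shows that $U(t)^T$ has the same law as $U(t)$.

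**Energy loss.** The associated walk can be killed only at $|m|\ge\ell-1$. Let $F(m)=g^{-(\ell-|m|)^2/4}$. From $|m|\le\ell-2$, a jump multiplies $F$ by at most $g^{\ell-|m|}$, and the total rate is at most $Cg^{|m|}$. So ${\cal A}F\le Cg^\ell F$ there.

By optional stopping, a walk started in $|m|\le5$ reaches $|m|\ge\ell-1$ before time $\tau$ with probability at most $Cg^{-(\ell-5)^2/4}$. Use (4), and apply Markov's inequality to the trace of $1-U(t)U(t)^T$ over the shells $|m|\le5$. For each $t\le\tau$, the operator $T=U(t)U(t)^T$ then satisfies the second bound in (19) with probability at least $0.9$.

**Small rotations barely change the law.** We bound total variation by entropy growth, as is done for random walks in Ref. [17]. Put $\eta=e^{-\ell^3}$ and
$$Z(t)=U(t)(1+\eta\,\Xi),$$
where $\Xi$ is an independent $d\times d$ matrix of independent standard Gaussian entries.

By (3), $U(t)$ and its inverse are bounded deterministically. The density $\rho_t$ of $Z(t)$ is thus a mixture of nondegenerate Gaussians with bounded parameters, which justifies integration by parts. Let $\partial_{j,a}$ denote differentiation along the divergence-free field $Z\mapsto b_{j,a}Z$. For $h(t)=-\int\rho_t\ln\rho_t$, the Fokker–Planck equation gives
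$$h'(t)=\tfrac12\sum_{j,a}g^j{\cal I}_{j,a}(t)-d\,{\rm tr}\,\Gamma^J,\qquad{\cal I}_{j,a}=\int\frac{(\partial_{j,a}\rho_t)^2}{\rho_t}.$$

Here ${\rm tr}\,\Gamma^J\le Cg^\ell$ and $h(0)\ge-d^2\ell^3$. Also $h(\tau)\le Cd^2$, since the entries of $Z$ have bounded second moments. So at some time $t\le\tau$,
$${\cal I}_{-1,2}+{\cal I}_{3,2}\le C\ell^5g^\ell .$$
Fix this $t$. For $O$ as in (18), the total variation distance between the laws of $Z(t)$ and $OZ(t)$ is at most
$$|s|\int|\partial_{j,2}\rho_t|\le|s|\sqrt{{\cal I}_{j,2}}\le C\ell^{-1/2}\le0.1 .$$

**Matching two copies.** Call a sample good if $T=UU^T$ satisfies the loss bound above and $\Xi$ has Hilbert–Schmidt norm at most $4d$. A sample is good with probability at least $0.8$.

Take independent copies $Z'$ and $Z''$. The good values of $Z'$ and $OZ''$ are covered by ${\cal N}\le(5/\eta)^{d^2}\le e^{C\ell^5}$ disjoint cubes of side $\eta$. Let $\alpha_i$ and $\beta_i$ be the probabilities that $Z'$ and $OZ''$, respectively, come from a good sample and lie in cube $i$. Then
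$$\sum_i\min(\alpha_i,\beta_i)\ge1-0.1-0.2-0.2=\tfrac12 .$$
By Cauchy–Schwarz, $\sum_i\alpha_i\beta_i\ge1/(4{\cal N})$.

With at least this probability, both samples are good and $Z'$, $OZ''$ share a cube. In that case $\|U'-OU''\|\le9d\eta$. Finally, $U(2t)$ has the law of $U'U''^T$. This proves (19) with $T=U''U''^T$.

## References

[1] R. H. Kraichnan, *Phys. Fluids* **11**, 945 (1968); *Phys. Rev. Lett.* **72**, 1016 (1994).

[2] K. Gawędzki and A. Kupiainen, *Phys. Rev. Lett.* **75**, 3834 (1995); M. Chertkov, G. Falkovich, I. Kolokolov and V. Lebedev, *Phys. Rev. E* **52**, 4924 (1995).

[3] E. Balkovsky and V. Lebedev, *Phys. Rev. E* **58**, 5776 (1998); A. Celani, A. Lanotte, A. Mazzino and M. Vergassola, *Phys. Rev. Lett.* **84**, 2385 (2000).

[4] A. Wirth and L. Biferale, *Phys. Rev. E* **54**, 4982 (1996); chao-dyn/9605015.

[5] M. H. Jensen, G. Paladin and A. Vulpiani, *Phys. Rev. A* **45**, 7214 (1992).

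[6] R. Benzi, L. Biferale and A. Wirth, *Phys. Rev. Lett.* **78**, 4926 (1997).

[7] K. H. Andersen and P. Muratore-Ginanneschi, "Shell model for time-correlated random advection of passive scalars", chao-dyn/9902007.

[8] S. Thalabard and A. A. Mailybaev, "From zero-mode intermittency to hidden symmetry in random scalar advection", arXiv:2402.04198.

[9] A. A. Mailybaev and S. Thalabard, arXiv:2605.26359; A. A. Mailybaev, arXiv:2608.25167.

[10] L. Biferale, I. Daumont, T. Dombre and A. Lanotte, "About coherent structures in random shell models for passive scalar advection", chao-dyn/9909003.

[11] D. Barbato, F. Flandoli and F. Morandin, arXiv:1007.1004; D. Barbato and F. Morandin, arXiv:1211.2910; L. A. Bianchi and F. Morandin, arXiv:2010.14341.

[12] S. Armstrong and S. Zahedi, "Anomalous scaling of structure functions in self-similar random incompressible flows", arXiv:2612.50939.

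[13] Y. Le Jan and O. Raimond, *Ann. Probab.* **30**, 826 (2002).

[14] G. Giacomin, H. Lacoin and F. L. Toninelli, *Comm. Pure Appl. Math.* **63**, 233 (2010).

[15] S. Agmon, *Lectures on Exponential Decay of Solutions of Second-Order Elliptic Equations*, Princeton University Press (1982).

[16] W.-L. Chow, *Math. Ann.* **117**, 98 (1939).

[17] A. Erschler and A. Karlsson, *Ann. Inst. Fourier* **60**, 2095 (2010); I. Benjamini, H. Duminil-Copin, G. Kozma and A. Yadin, *Ann. Probab.* **43**, 2332 (2015).
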